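\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\Sm}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathfrak P}
\newcommand{\tB}{\widetilde B}
\newcommand{\dd}{\mathrm d}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
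\title{Exponential mixing for the white-forced Navier--Stokes system in arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential mixing for the two-dimensional Navier--Stokes system with additive white-in-time noise in the whole space and, under the no-slip condition, in any planar domain. We assume only that there is damping or that the Poincar\'e inequality holds, and this assumption is necessary. No spatial decay or smoothness is required of the force or the noise. The number of forced modes can moreover be fixed once and for all: eighteen explicit modes, or nine in $\R^2$, suffice for every viscosity and every deterministic force. When the deterministic force vanishes, three modes supported in an arbitrarily small disc are enough, and in $\R^2$ so is a single generic mode.

Weighted estimates are replaced by the observation that the part of the initial condition which is lost in a weak limit evolves asymptotically like an unforced flow. This reduces mixing to two qualitative controllability properties.

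\medskip\noindent
{\bf AMS subject classifications:} 35Q30, 35R60, 37A25, 60H15, 93B05

\medskip\noindent
{\bf Keywords:} Stochastic Navier--Stokes system, exponential mixing, unbounded domain, degenerate noise, localized noise, controllability
\end{abstract}

\tableofcontents

\section{Introduction}

The long-time statistics of the white-forced two-dimensional Navier--Stokes (NS) system are well understood on compact domains. If the noise acts on sufficiently many modes, the law of the solution converges exponentially fast to a unique stationary measure; see the book~\cite{KS12}. On the torus, a fixed finite set of Fourier modes is enough for all viscosities~\cite{HM06,HM08}. Both results depend on compact Sobolev embeddings, and the second also uses the explicit interaction of Fourier modes.

Neither tool is available in a general domain. Nersesyan and Zhao~\cite{NZ24} obtained the first mixing result for the white-forced system in an unbounded domain, namely for the damped system in $\R^2$. Zhao~\cite{Z26} then treated Poincar\'e domains with the no-slip condition. In these works the rate is polynomial, the noise takes values in $H^1$, and the number of forced modes depends on the viscosity. The present paper removes these three restrictions.

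\subsection{The main result}

Let $D\subset\R^2$ be a non-empty connected open set. It may be the whole plane, and nothing is assumed about its boundary. For $\nu>0$ and $a\ge0$, we consider
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+au+\nabla p=h+\partial_tW,\qquad x\in D,\\
\diver u=0,\qquad u|_{\partial D}=0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Let $\VV$ be the space of divergence-free fields in $C_0^\infty(D;\R^2)$, and let $H$ and $V$ be its closures in $L^2$ and $H^1$. Denote by $\|\cdot\|$ the norm of $L^2$ and by $\Pi$ the orthogonal projection onto $H$. We assume that, for some $\alpha>0$,
\begin{equation}\label{coer}
\|u\|_V^2:=\nu\|\nabla u\|^2+a\|u\|^2\ge\alpha\|u\|^2,\qquad u\in V.
\end{equation}
This holds in every domain if $a>0$, and in every Poincar\'e domain if $a=0$. The force $h$ belongs to the dual space $V'$, and
\begin{equation}\label{noise}
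W(t)=\sum_{j\ge1}\beta_j(t)g_j,\qquad g_j\in H,\qquad \mathcal B_0:=\sum_{j\ge1}\|g_j\|^2<\infty,
\end{equation}
where the $\beta_j$ are independent standard Brownian motions. Let $\HH_0$ be the closed linear span of the $g_j$. When $D=\R^2$, we write $H^\infty$ for the Fr\'echet space of fields in $H$ that belong to all the Sobolev spaces $H^s$.

We call \eqref{NS} \emph{exponentially mixing} if it has a unique stationary measure $\mu$ on $H$ and there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
\Big|\E f(u(t))-\int_Hf\,\dd\mu\Big|\le C\|f\|_{\lip}\,e^{-\gamma t}\,(1+\|u_0\|)
\end{equation}
for all $t\ge0$, all $u_0\in H$, and all bounded Lipschitz functions $f:H\to\R$.

\begin{maintheorem}
Under the condition \eqref{coer}, the following statements hold.
\begin{itemize}
\item[\bf(A)] Let $h\in V'$, let $\{e_j\}$ be any orthonormal basis in $H$, and let $\mathcal K\subset\ell^2$ be compact. There is an integer $N_0$ such that \eqref{NS} is exponentially mixing whenever $g_j=b_je_j$ with $\{b_j\}\in\mathcal K$ and $b_j\ne0$ for $1\le j\le N_0$.

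\item[\bf(B)] There is a set $\mathcal E\subset V$ of at most $18$ smooth fields ($9$ if $D=\R^2$), depending only on $D$, with the following property. For all $\nu$, $a$, and $h\in V'$, the system \eqref{NS} is exponentially mixing whenever $\mathcal E\subset\HH_0$.

\item[\bf(C)] Let $\omega\subset D$ be open and non-empty. There is a three-dimensional space $\HH_\omega\subset\VV$ of fields supported in $\omega$ such that, for all $\nu$ and $a$, the system \eqref{NS} is exponentially mixing whenever $\HH_0=\HH_\omega$ and $h\in\HH_\omega$.

\item[\bf(D)] Let $D=\R^2$. There is a residual set $\mathcal G\subset H^\infty$ such that, for all $e\in\mathcal G$, $\nu,a>0$, and $b_1,b_2\ne0$, the system \eqref{NS} is exponentially mixing in each of the following cases:
\begin{itemize}
\item[\rm(i)] $W=b_1\beta_1e$ and $h\in\R e$;
\item[\rm(ii)] $W=b_1\beta_1e+b_2\beta_2\,\Pi(e\cdot\nabla)e$ and $h\in H^\infty$ is arbitrary.
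\end{itemize}
\end{itemize}
\end{maintheorem}

Part (A) contains the main theorem of~\cite{NZ24}, with an exponential rate in place of a polynomial one. That theorem assumes $\varphi h\in L^2$ and a bound on $\sum b_j^2(\|\varphi e_j\|^2+\|\varphi\curl e_j\|^2)$, where $\varphi=(1+|x|^2)^{1/4}$. The weights in this sum tend to infinity with $j$, since the corresponding unit ball is compact in~$H$. Hence the bound defines a compact set $\mathcal K\subset\ell^2$. Part (A) improves the finite-energy theorem of~\cite{Z26} in the same way. Taking $\mathcal K$ to be a point shows that every non-degenerate trace-class noise is exponentially mixing.

The result is sharp in three respects. If the Poincar\'e inequality fails in $V$, as it does for $D=\R^2$, then the convergence cannot be faster than $e^{-at}$ (Proposition~\ref{P:lower}). Thus the exponential form of the rate is optimal, and \eqref{coer} is necessary for \eqref{mix}. In addition, the number of modes in (D)(i) cannot be lowered.

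Some questions are left open. We do not know whether one mode, or a localized noise, suffices for an arbitrary $h$. The number $18$ is probably not minimal. The proof gives no explicit value for $N_0$ or $\gamma$, and solutions of infinite energy are not considered.

\subsection{Literature review and the scheme of the proof}

Stationary measures in unbounded domains were constructed by Brze\'zniak and Li~\cite{BL06}, using the energy method of Ball and Rosa~\cite{R98}. For bounded noise, exponential mixing in Poincar\'e domains is due to Nersesyan~\cite{N22}. For white noise, the closest works are~\cite{NZ24} and~\cite{Z26}. Both prove Foia\c{s}--Prodi estimates that fail with polynomially small probability. The first uses space-time weights, and the second uses asymptotic compactness. Uniformity of $N_0$ over a compact subset of $\ell^2$ also appears in~\cite{Z26}.

Parts (B)--(D) extend the theory of Hairer and Mattingly~\cite{HM06,HM08,HM11} beyond the torus. Parts (B) and (C) appear to be new even for a smooth bounded domain. We know of no earlier finite saturating set for the no-slip condition; compare the discussion in~\cite{R24}. For noise localized in space, Shirikyan~\cite{S15} treated bounded forces. Liu, Xiang, and Zhang~\cite{LXZ26} treated, under slip conditions, a force generated by a stochastic heat equation with sufficiently many excited modes. They leave the case of direct white forcing open, and they mention related work in progress by Hern\'andez-Santamar\'ia, Le Balc'h, and Peralta, which we have not seen.

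Our proof uses the weak compactness of balls in $H$. If $u_0^n\wto u_0$, then the difference of the corresponding solutions satisfies the unforced NS system up to an error that tends to zero. Its total dissipation is therefore bounded by the initial energy, uniformly in time, and it changes the growth of perturbations only by a bounded factor. As a result, a control that stabilizes the linearized equation at one point also works in a weak neighborhood of that point. This yields a contraction in one fixed time step, and hence an exponential rate.

Several ingredients come from earlier work. Turning a control into a transformation of the noise is the method of~\cite{S15,KNS20}. Liu and Lu~\cite{LL26} obtained a spectral gap for a wave equation from a qualitative criterion close to ours, based on a stable--compact decomposition and on the density of the range of the Malliavin derivative. The last step of our criterion is a weak Harris argument~\cite{HMS11} with a weighted H\"older distance of the type used in~\cite{BKS20}. Brackets are extracted from the roughness of the noise as in~\cite{MP06,HM11}. The nonlinear controllability argument is that of Agrachev and Sarychev~\cite{AS06}, in the scaling form of~\cite{GHM18}.

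The saturating sets rest on a separate observation. Two rigid rotations act on compactly supported flows as the Euclidean Lie algebra, and this action has an explicit vector whose orbit is almost dense. For (D), we use the quadratic interaction of fast oscillations, familiar from convex integration~\cite{DS09}.

\smallskip
The paper is organized as follows. Section~\ref{S:crit} states a criterion for mixing and reduces it to recurrence and squeezing properties. Sections~\ref{S:growth} and~\ref{S:stab} contain the growth and stability estimates, and Section~\ref{S:proof} completes the proof of the criterion. Section~\ref{S:control} is devoted to controllability and to part (A). Parts (B)--(D) are proved in Section~\ref{S:deg}. Three auxiliary results are placed in the Appendix.

\subsubsection*{Notation}

The bracket $\langle\cdot,\cdot\rangle$ denotes the inner product in $L^2$ and the duality between $V'$ and~$V$. The open ball in $H$ is $B_H(u,R)$, and $\|f\|_{\lip}$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$. The dual norm on measures is $\|\cdot\|_{\mathcal L}^*$. We put $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $D_t=(0,t)\times D$. The operator $Q:\ell^2\to H$ is defined by $Qx=\sum x_jg_j$. We use the spaces
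\[
\XX_t=\{y\in L^2(0,t;V):\partial_ty\in L^2(0,t;V')\},\qquad \YY_t=C([0,t];H)\cap L^2(0,t;V).
\]
The Ladyzhenskaya inequality $\|u\|_{L^4}^2\le\sqrt2\|u\|\|\nabla u\|$ and the standard trace theorem give continuous embeddings $\XX_t\subset\YY_t\subset L^4(D_t)$.

\section{A criterion for exponential mixing}\label{S:crit}

Let $A:V\to V'$ be the operator associated with the form \eqref{coer}. Put
\[
\langle B(u,v),w\rangle=\int_D(u\cdot\nabla)v\cdot w\,\dd x,\quad B(u)=B(u,u),\quad \tB(u,v)=B(u,v)+B(v,u).
\]
Then $\langle B(u,v),v\rangle=0$ and $\|B(u,v)\|_{V'}\le\nu^{-1/2}\big\||u||v|\big\|$.

We recall the standard well-posedness theory; see Chapter~III of~\cite{T79} and~\cite{BL06}. For $u_0\in H$ and $z\in\YY_t$, the problem
\begin{equation}\label{y}
\partial_ty+Ay+B(y+z)=h,\qquad y(0)=u_0
\end{equation}
has a unique solution $y\in\XX_t$. The map $(u_0,z)\mapsto y$ is continuous and bounded on bounded sets. The solution of \eqref{NS} is $u=y+z$ with
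\[
z(t)=\int_0^te^{-(t-s)A}\,\dd W(s).
\]
This $z$ is a centered Gaussian element of $\YY_t$, and $\E\|z\|_{\YY_t}^2\le C_t\mathcal B_0$. The solutions form a Feller family, with transition function $P_t(u_0,\cdot)$ and semigroup $\PP_t$. We write $S_t(u_0,\zeta)$ for the solution obtained when $\partial_tW$ is replaced by a control $\zeta\in L^2(0,t;H)$.

For $u\in\YY_t$ and $\delta\ge0$, we also consider the problem
\begin{equation}\label{rho}
\partial_t\rho+A\rho+\tB(u,\rho)+\delta B(\rho)=\zeta,\qquad\rho(0)=\xi.
\end{equation}
It has a unique solution in $\XX_t$ for any $\xi\in H$ and $\zeta\in L^2(0,t;V')$. If $u$ solves \eqref{NS}, then $u+\delta\rho$ solves \eqref{NS} with the initial condition $u_0+\delta\xi$ and the additional force $\delta\zeta$. The case $\delta=0$ is the linearized equation.

Fix a number $K>0$ with $K\ge\mathcal B_0+2\|h\|_{V'}^2$, and set
\[
c_0=\frac4{\nu^2},\quad\kappa=\frac\alpha{4K},\quad r=\min\Big\{\frac12,\frac\kappa{4c_0}\Big\},\quad\Psi(u)=e^{\kappa\|u\|^2/2}.
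\]
Define $T,R>0$ by
\begin{equation}\label{TR}
e^{-r\alpha T}=\tfrac1{32},\qquad e^{\kappa R^2/4}=8e^{\alpha T/16}.
\end{equation}
These numbers depend only on $\nu$, $\alpha$, and $K$. For the solution $u$ of \eqref{NS} issued from $u_0$, introduce the random variable
\[
\mathfrak m(u_0,\xi)=\inf\big\{\|\rho(T)\|:\ \rho\text{ solves \eqref{rho} with }\delta=0,\ \zeta\in L^2(0,T;\HH_0)\big\}.
\]
The criterion involves two conditions.
\begin{itemize}
\item[\bf(I)] There is $\hat u\in H$ with the following property. For any $R',\eps>0$, there are arbitrarily large times $t$ such that every $u_0$ with $\|u_0\|\le R'$ admits a control $\zeta\in L^2(0,t;\HH_0)$ with $\|S_t(u_0,\zeta)-\hat u\|<\eps$.
\item[\bf(S)] $\E\,\mathfrak m(u_0,\xi)^{2r}\le\frac1{16}\Psi(u_0)$ whenever $\|u_0\|\le R$ and $\|\xi\|\le1$.
\end{itemize}
No bound on the size of the controls is required in either condition.

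\begin{theorem}\label{T:crit}
If {\rm(I)} and {\rm(S)} hold, then \eqref{NS} is exponentially mixing.
\end{theorem}

We deduce this from the next result, which is proved in Section~\ref{S:proof}. In its statement, $u$ and $u'$ are the solutions issued from $u_0$ and $u_0'$.

\begin{theorem}\label{T:rs}
Under {\rm(I)} and {\rm(S)}, the following properties hold.
\begin{enumerate}
\item {\rm\bf(Recurrence)} For any $R',\eps>0$, there are $T_1\ge T$ and $p>0$ such that $P_{T_1}(u_0,B_H(\hat u,\eps))\ge p$ for $\|u_0\|\le R'$.
\item {\rm\bf(Squeezing)} There is $\delta_0\in(0,1]$ with the following property. Let $\delta=\|u_0-u_0'\|$, and suppose that $\|u_0\|>R$ or $\delta\le\delta_0$. Then there is an $H$-valued random variable $v$ such that
\begin{gather}
\E\big(\Psi(u(T))\|u(T)-v\|^r\big)\le\tfrac12\Psi(u_0)\delta^r,\label{sq1}\\
|\E f(v)-\E f(u'(T))|\le\delta^r\,\E|f(u'(T))|\label{sq2}
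\end{gather}
for all bounded Borel functions $f$. If $\|u_0\|>R$, one can take $v=u'(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Let $F(u)=\|u\|^r$ and $K_1=(K/\alpha)^{r/2}$. The estimate \eqref{G1} below and Jensen's inequality give
\begin{equation}\label{Lyap}
\E F(u(t))\le e^{-r\alpha t/2}F(u_0)+K_1,
\end{equation}
and the exponential factor is at most $1/2$ for $t\ge T$. For parameters $L>1$ and $\lambda\in(0,1]$, put
\[
d_1(u,u')=L\Psi(u)\|u-u'\|^r,\qquad d_2(u,u')=1+\lambda(F(u)+F(u')).
\]
Let $d=\min\{d_1,d_2\}$, and let $[f]$ be the supremum of $|f(u)-f(u')|/d(u,u')$ over $u\ne u'$.

\smallskip\noindent{\it Step 1.} We find $T_1\ge T$ and $\theta<1$ such that, for every pair $u_0\neq u_0'$, there is $s\in\{T,T_1\}$ with
\begin{equation}\label{contr}
|\PP_sf(u_0)-\PP_sf(u_0')|\le\theta[f]\,d(u_0,u_0')
\end{equation}
for all bounded continuous $f$. We may assume that $[f]=1$ and $f(0)=0$, so that $|f|\le1+F$. Let $\Sigma=F(u_0)+F(u_0')$. Below, $d_1$ and $d_2$ without arguments are evaluated at $(u_0,u_0')$.

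Suppose first that $d_1\le d_2$, and take $s=T$. If $\|u_0\|>R$, then \eqref{sq1} bounds the left-hand side of \eqref{contr} by $d_1/2$. If $\|u_0\|\le R$, then $L\delta^r\le1+2R^r+\delta^r$. Fix $L$, independently of $\lambda$, so large that this inequality forces $\delta\le\delta_0$ and that $1+(R+1)^r+K_1\le L/4$. By \eqref{sq1}--\eqref{Lyap}, the left-hand side of \eqref{contr} is at most
\[
\E\,d_1(u(T),v)+\delta^r\big(1+\E F(u'(T))\big)\le\tfrac34d_1.
\]

Suppose next that $d_2<d_1$ and $\Sigma\ge8K_1$. Take $s=T$ again. By \eqref{Lyap},
\[
\E\,d_2(u(T),u'(T))\le1+\tfrac34\lambda\Sigma\le\frac{1+6\lambda K_1}{1+8\lambda K_1}\,d_2.
\]

Suppose finally that $d_2<d_1$ and $\Sigma<8K_1$. Choose $\eps$ such that $d_1\le1/2$ on $B_H(\hat u,\eps)^2$. Let $T_1$ and $p$ be given by the recurrence property with $R'=(8K_1)^{1/r}$. If $u$ and $u'$ are driven by independent noises, then
\[
\E\,d(u(T_1),u'(T_1))\le\E\,d_2(u(T_1),u'(T_1))-\tfrac12p^2\le1+6\lambda K_1-\tfrac12p^2.
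\]
For $\lambda=\min\{1,p^2/(24K_1)\}$, this is at most $(1-p^2/4)d_2$. This proves \eqref{contr}.

\smallskip\noindent{\it Step 2.} By \eqref{contr} and the semigroup property,
\[
[\PP_tf]\le\theta\max\{[\PP_{t-T}f],[\PP_{t-T_1}f]\},\qquad t\ge T_1.
\]
For $t\le T_1$, the estimate \eqref{G5} below gives
\[
|\PP_tf(u_0)-\PP_tf(u_0')|\le2\|f\|_{\lip}\min\{1,\E\|u(t)-u'(t)\|^r\}\le C\|f\|_{\lip}\,d(u_0,u_0').
\]
Hence $[\PP_tf]\le Ce^{-\gamma t}\|f\|_{\lip}$ for some $\gamma>0$, and so
\begin{equation}\label{two}
\|P_t(u_0,\cdot)-P_t(u_0',\cdot)\|_{\mathcal L}^*\le Ce^{-\gamma t}\big(1+F(u_0)+F(u_0')\big).
\end{equation}
Together with \eqref{Lyap}, this yields $\|P_{t+s}(0,\cdot)-P_t(0,\cdot)\|^*_{\mathcal L}\le Ce^{-\gamma t}$ for all $s\ge0$. The dual-Lipschitz metric is complete, so $P_t(0,\cdot)$ converges at this rate to a probability measure $\mu$. It is stationary by the Feller property, and \eqref{two} gives \eqref{mix}. Uniqueness follows from \eqref{mix} by dominated convergence.
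\end{proof}

\section{Growth estimates}\label{S:growth}

Only the classical energy estimates are needed.

\begin{proposition}
The solution of \eqref{NS} satisfies, for all $t\ge0$,
\begin{gather}
\E\|u(t)\|^2\le e^{-\alpha t}\|u_0\|^2+K/\alpha,\label{G1}\\
\E\exp\Big(\kappa\int_0^t\|u\|_V^2\,\dd s\Big)\le\exp\big(\kappa\|u_0\|^2+\kappa Kt\big),\label{G2}\\
\E\exp\big(\kappa\|u(t)\|^2\big)\le2\exp\big(\kappa e^{-\alpha t}\|u_0\|^2\big).\label{G3}
\end{gather}
\end{proposition}

\begin{proof}
The It\^o formula gives
\[
\dd\|u\|^2+\tfrac32\|u\|_V^2\,\dd s\le K\,\dd s+\dd M,\qquad M=2\int\langle u,\dd W\rangle,
\]
and $\dd\langle M\rangle\le4\mathcal B_0\|u\|^2\dd s\le\kappa^{-1}\|u\|_V^2\,\dd s$. This implies \eqref{G1}. Since $\exp(\kappa M-\kappa^2\langle M\rangle/2)$ is a supermartingale, it also implies \eqref{G2}. For \eqref{G3}, let $k(s)=\kappa e^{-\alpha(t-s)}$ with $s\le t$. Then
\[
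\dd(k\|u\|^2)\le kK\,\dd s+k\,\dd M-\tfrac12k^2\,\dd\langle M\rangle,
\]
and $\int_0^tkK\,\dd s\le1/4$. We conclude by the same supermartingale argument.
\end{proof}

\begin{lemma}\label{L:rho}
For any $u\in\YY_t$ and $\delta\ge0$, the solution of \eqref{rho} satisfies
\begin{equation}\label{G4}
\|\rho(t)\|^2\le\Big(e^{-\alpha t}\|\xi\|^2+2\|\zeta\|^2_{L^2(0,t;V')}\Big)\exp\Big(c_0\int_0^t\|u\|_V^2\,\dd s\Big).
\end{equation}
It stays bounded in $\XX_t$ when $u$, $\delta$, $\xi$, and $\zeta$ range over bounded sets.
\end{lemma}

\begin{proof}
We have $|\langle B(\rho,u),\rho\rangle|\le\sqrt2\nu^{-1}\|u\|_V\|\rho\|\|\rho\|_V$. Therefore
\[
\partial_t\|\rho\|^2+\|\rho\|_V^2\le c_0\|u\|_V^2\|\rho\|^2+2\|\zeta\|_{V'}^2.
\]
Both assertions follow from Gronwall's inequality and the equation.
\end{proof}

Let $u$ be the solution of \eqref{NS}, and let $\|\xi\|\le1$. Since $rc_0\le\kappa/4$, the estimates \eqref{G2} and \eqref{G4} give
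\begin{equation}\label{G5}
\E\|\rho(t)\|^{2r}\le e^{\alpha t/16}\Psi(u_0)^{1/2}\qquad\text{if }\zeta=0.
\end{equation}
If $\zeta$ is random and its norm in $L^2(0,T;H)$ is at most a constant $\Lambda$, they give
\begin{equation}\label{G6}
\E\|\rho(T)\|^{4r}\le C_\Lambda\Psi(u_0).
\end{equation}
The control need not be adapted here, because \eqref{G4} is a pathwise estimate.

\section{Stability under weak convergence}\label{S:stab}

This section is deterministic. We begin with a consequence of local compactness.

\begin{lemma}\label{L:comp}
Let $q_n\wto0$ in $\XX_t$.
\begin{itemize}
\item[\rm(a)] If $v\in\YY_t$ is fixed, then $\tB(v,q_n)\to0$ strongly in $L^2(0,t;V')$.
\item[\rm(b)] If $v_n$ is bounded in $\YY_t$, then $\tB(v_n,q_n)\wto0$ weakly in $L^2(0,t;V')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U\subset D$ be bounded, and let $\{f_j\}\subset\VV$ be dense in $H$. Extension by zero and Rellich's theorem show that the restriction $V\to L^2(U)$ is compact. Arguing by contradiction, for each $\eps>0$ we find $C$ and $J$ such that
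\[
\|q\|_{L^2(U)}\le\eps\|q\|_V+C\sum_{j\le J}|\langle q,f_j\rangle|,\qquad q\in V.
\]
The functions $\langle q_n,f_j\rangle$ tend to zero weakly in $H^1(0,t)$, hence strongly in $L^2(0,t)$. Thus $q_n\to0$ in $L^2((0,t)\times U)$.

The sequence $q_n$ is also bounded in $L^4(D_t)$. Approximating $v$ in $L^4(D_t)$ by bounded functions with bounded support, we get $|v||q_n|\to0$ in $L^2(D_t)$. This proves (a). In case (b), the tensors $v_n\otimes q_n$ are bounded in $L^2(D_t)$ and tend to zero locally in $L^1$, so they tend to zero weakly in $L^2(D_t)$.
\end{proof}

The next proposition takes the place of the Foia\c{s}--Prodi estimate. Its essential feature is that $R_*$ is not multiplied by $t$ in \eqref{K2}.

\begin{proposition}\label{P:key}
Let $u_0^n\wto u_0$ in $H$, let $z^n\to z$ in $\YY_t$, and put $R_*=\limsup\|u_0^n\|$. Let $u^n=y^n+z^n$ and $u=y+z$ be defined by \eqref{y}. Then
\begin{equation}\label{K1}
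\limsup_{n\to\infty}\|u^n(t)-u(t)\|\le e^{-\alpha t}R_*.
\end{equation}
Suppose also that $\xi^n\wto\xi$, $\|\xi^n\|\le1$, $\delta_n\to0$, and $\zeta\in L^2(0,t;H)$. Let $\rho^n$ and $\rho$ solve \eqref{rho} with the data $(u^n,\delta_n,\xi^n,\zeta)$ and $(u,0,\xi,\zeta)$. Then
\begin{equation}\label{K2}
\limsup_{n\to\infty}\|\rho^n(t)-\rho(t)\|^2\le\exp\big(-\alpha t+c_0R_*^2/2\big).
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1.} The sequence $y^n$ is bounded in $\XX_t$. By Lemma~\ref{L:comp}, each of its weak limit points solves \eqref{y}. Uniqueness gives $q^n:=y^n-y\wto0$ in $\XX_t$. With $s^n=z^n-z$, we have
\[
\partial_tq^n+Aq^n+B(q^n)=-\tB(u,q^n)-\tB(u+q^n,s^n)-B(s^n).
\]
The right-hand side tends to zero in $L^2(0,t;V')$, by Lemma~\ref{L:comp}(a) and because $s^n\to0$ in $L^4(D_t)$. Weak convergence gives $\limsup\|q^n(0)\|^2=R_*^2-\|u_0\|^2\le R_*^2$. Taking the inner product with $q^n$, we obtain
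\[
\|q^n(t)\|^2\le e^{-2\alpha t}R_*^2+o(1),\qquad 2\int_0^t\|q^n\|_V^2\,\dd s\le R_*^2+o(1).
\]
This proves \eqref{K1} and shows that
\begin{equation}\label{K3}
\limsup_{n\to\infty}\int_0^t\|u^n-u\|_V^2\,\dd s\le R_*^2/2.
\end{equation}

\noindent{\it Step 2.} By Lemma~\ref{L:rho}, the sequence $\rho^n$ is bounded in $\XX_t$. As in Step 1, we get $\sigma^n:=\rho^n-\rho\wto0$ in $\XX_t$. The equation for $\sigma^n$ is
\[
\partial_t\sigma^n+A\sigma^n+\tB(u^n-u,\sigma^n)=-\tB(u,\sigma^n)-\tB(q^n+s^n,\rho)-\delta_nB(\rho^n).
\]
By Lemma~\ref{L:comp}(a), the right-hand side again tends to zero in $L^2(0,t;V')$. Moreover, $\limsup\|\sigma^n(0)\|\le1$. We apply \eqref{G4} with $u^n-u$ in place of $u$ and use \eqref{K3} to obtain \eqref{K2}.
\end{proof}

We use \eqref{K2} with $t=T$, along sequences for which $\Psi(u_0^n)$ has a limit $\Psi_*$. Then $\Psi(u_0)\le\Psi_*=e^{\kappa R_*^2/2}$. Since $2r\le1$ and $rc_0\le\kappa$, it follows from \eqref{TR} that
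\begin{equation}\label{K4}
\limsup_{n\to\infty}\|\rho^n(T)\|^{2r}\le\|\rho(T)\|^{2r}+\tfrac1{32}\Psi_*.
\end{equation}

\section{Proof of Theorem \ref{T:rs}}\label{S:proof}

\subsection{Recurrence}

The support of the centered Gaussian law of $z$ in $\YY_t$ contains its Cameron--Martin space. It therefore contains $\int_0^\cdot e^{-(\cdot-s)A}\zeta(s)\,\dd s$ for every $\zeta\in L^2(0,t;\HH_0)$. By continuity, $S_t(u_0,\zeta)$ belongs to the support of $P_t(u_0,\cdot)$.

Condition (I) thus provides $T_1\ge T$ such that $e^{-\alpha T_1}R'<\eps/2$ and
\[
P_{T_1}(u_0,B_H(\hat u,\eps/2))>0\qquad\text{for }\|u_0\|\le R'.
\]
Suppose that $P_{T_1}(u_0^n,B_H(\hat u,\eps))\to0$ for a sequence with $\|u_0^n\|\le R'$. We may assume that $u_0^n\wto u_0$. On the event $\{\|u(T_1)-\hat u\|<\eps/2\}$, the estimate \eqref{K1} gives $\|u^n(T_1)-\hat u\|<\eps$ for all large $n$. This event has positive probability, which contradicts Fatou's lemma.

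\subsection{Squeezing}

By \eqref{G3} and \eqref{TR}, we have $\E\Psi(u(T))^2\le2\Psi(u_0)$. By the Cauchy--Schwarz inequality, \eqref{sq1} is therefore a consequence of
\begin{equation}\label{sq3}
\E\|u(T)-v\|^{2r}\le\tfrac18\Psi(u_0)\delta^{2r}.
\end{equation}
If $\|u_0\|>R$, then \eqref{sq3} holds with $v=u'(T)$, by \eqref{G5} and \eqref{TR}.

For $\|u_0\|\le R$, we argue by contradiction. Suppose that there are pairs $u_0^n$ and $u_0^n+\delta_n\xi^n$, with $\|u_0^n\|\le R$, $\|\xi^n\|=1$, and $0<\delta_n\to0$, for which no $v$ satisfies both \eqref{sq2} and \eqref{sq3}. We may assume that $u_0^n\wto u_0$, $\xi^n\wto\xi$, and $\Psi(u_0^n)\to\Psi_*$.

\smallskip\noindent{\it Step 1: a control at the limit point.} Let $\{\mathfrak e_i\}$ be an orthonormal basis in $L^2(0,T;\ell^2)$, and let $X_i=\int_0^T\langle\mathfrak e_i,\dd\beta\rangle_{\ell^2}$. The $X_i$ are independent standard Gaussian variables that generate the noise on $[0,T]$. Denote by $\rho_\zeta$ the solution of \eqref{rho} with the data $(u,0,\xi,\zeta)$.

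Take a sequence of finite linear combinations of the $Q\mathfrak e_i$ that is dense in $L^2(0,T;\HH_0)$. The minimum of $\|\rho_\zeta(T)\|$ over its first $k$ terms decreases to $\mathfrak m(u_0,\xi)$ as $k\to\infty$. By (S) and dominated convergence, there is a random control $\zeta$, taking finitely many of these values, such that
\begin{equation}\label{ctrl}
\E\|\rho_\zeta(T)\|^{2r}<\tfrac5{64}\Psi(u_0).
\end{equation}
Its coefficients are limits in probability of uniformly bounded, smooth, compactly supported functions of finitely many $X_i$. In view of \eqref{G6}, we can therefore achieve \eqref{ctrl} with
\[
\zeta=\sum_{i\le l}\Phi_i(X)Q\mathfrak e_i,\qquad X=(X_1,\dots,X_l),\qquad\Phi\in C_0^\infty(\R^l;\R^l).
\]

\noindent{\it Step 2: the same control along the sequence.} Let $\rho^n$ solve \eqref{rho} with the data $(u^n,\delta_n,\xi^n,\zeta)$, and put $v_n=u^n(T)+\delta_n\rho^n(T)$. The estimate \eqref{K4} holds almost surely, and the variables $\|\rho^n(T)\|^{2r}$ are uniformly integrable by \eqref{G6}. Hence
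\[
\limsup_{n\to\infty}\E\|\rho^n(T)\|^{2r}\le\tfrac5{64}\Psi(u_0)+\tfrac1{32}\Psi_*<\tfrac18\Psi_*.
\]
Thus $v_n$ satisfies \eqref{sq3} for large $n$.

\smallskip\noindent{\it Step 3: the law of $v_n$.} Let $z_i(t)=\int_0^te^{-(t-s)A}Q\mathfrak e_i(s)\,\dd s$. Since $\E(X_iz)=z_i$, we have $z=\sum_{i\le l}X_iz_i+z^\perp$, where $z^\perp$ is independent of $X$. The solution issued from $u_0^n+\delta_n\xi^n$, taken at time $T$, is a measurable function $G_n(X,z^\perp)$. By construction,
\[
v_n=G_n(X+\delta_n\Phi(X),z^\perp).
\]
For large $n$, the map $x\mapsto x+\delta_n\Phi(x)$ is a diffeomorphism of $\R^l$. It is $O(\delta_n)$-close to the identity in $C^1$ and equals the identity outside a fixed compact set. Consequently, the law of $X+\delta_n\Phi(X)$ has density $1+O(\delta_n)$, uniformly on $\R^l$, with respect to the law of $X$. As $r<1$, the inequality \eqref{sq2} holds for large $n$. This contradiction completes the proof of Theorem~\ref{T:rs}.\qed

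\section{Controllability}\label{S:control}

It remains to verify (I) and (S) in each part of the Main Theorem.

\subsection{Proof of part (A)}

\begin{lemma}\label{L:small}
There is $\eps_0>0$, depending only on $\nu$ and $\alpha$, such that {\rm(I)} holds if $\|h-\bar h\|_{V'}\le\eps_0$ for some $\bar h\in\HH_0$.
\end{lemma}

\begin{proof}
For small $\eps_0$, the contraction principle gives a solution of $A\hat u+B(\hat u)=h-\bar h$ with $c_0\|\hat u\|_V^2\le\alpha/2$. Then \eqref{G4} yields
\[
\|S_t(u_0,-\bar h)-\hat u\|^2\le e^{-\alpha t/2}\|u_0-\hat u\|^2.\qedhere
\]
\end{proof}

The span of $\{e_j\}$ is dense in $V'$, so (I) holds when $N_0$ is large. Fix one value of $K$ for all $b\in\mathcal K$, and suppose that no $N_0$ guarantees (S). Then there are $b^n\in\mathcal K$, with $b_j^n\ne0$ for $j\le n$, and points $\|u_0^n\|\le R$, $\|\xi^n\|\le1$ such that
\[
\E\,\mathfrak m_n^{2r}>\tfrac1{16}\Psi(u_0^n).
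\]
Here $\mathfrak m_n=\mathfrak m(u_0^n,\xi^n)$ is computed with the coefficients $b^n$. Passing to a subsequence, we may assume that $b^n\to b$ in $\ell^2$, $u_0^n\wto u_0$, $\xi^n\wto\xi$, and $\Psi(u_0^n)\to\Psi_*$. Using the same Brownian motions for all $n$, we may also assume that $z^n\to z$ in $\YY_T$ almost surely.

Fix a realization, and let $\rho_0$ solve \eqref{rho} with the data $(u,0,\xi,0)$. The function $(1-t/T)\rho_0$ solves the same problem with $\zeta=-\rho_0/T$, and it vanishes at time $T$. Project this control onto the span of $e_1,\dots,e_N$. For large $N$, the resulting solution satisfies $\|\rho(T)\|^{2r}\le\eps$, and the projected control is admissible for all $n\ge N$. Since $\eps$ is arbitrary, \eqref{K4} gives $\limsup\mathfrak m_n^{2r}\le\Psi_*/32$ almost surely.

The variables $\mathfrak m_n^{2r}$ are uniformly integrable, by \eqref{G6} with $\zeta=0$. Therefore $\limsup\E\,\mathfrak m_n^{2r}\le\Psi_*/32$, which is a contradiction. Part (A) now follows from Theorem~\ref{T:crit}.\qed

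\subsection{The linearized equation}

Let $\Sm$ be the closure of $\VV$ in $H^3(D)$. If $e,f\in\Sm$, then $f$ and $\nabla f$ are bounded, and $Af$ and $B(e,f)$ belong to $H$. For $e\in\Sm$, we say that a closed subspace $M\subset H$ is \emph{$e$-invariant} if $\tB(e,f)\in M$ for all $f\in M\cap\Sm$.

Let $u$ be the solution of \eqref{NS}. The adjoint of the linearized equation is
\begin{equation}\label{adj}
\langle\partial_t\phi,f\rangle=\langle Af+\tB(u,f),\phi\rangle,\qquad f\in V.
\end{equation}
For each $\phi(T)\in H$, the Galerkin method and the energy estimate of Lemma~\ref{L:rho} give a solution $\phi\in\YY_T$. Its time derivative belongs to $L^2(0,T;V')+L^{4/3}(D_T)$, and hence to the dual of $\mathcal Z=L^2(0,T;V)\cap L^4(D_T)$. Set
\[
M_\phi=\{f\in H:\langle f,\phi(t)\rangle=0\text{ for all }t\in[0,T]\}.
\]

\begin{lemma}\label{L:dual}
Suppose that, for each $u_0$, almost surely every solution of \eqref{adj} with $\HH_0\subset M_\phi$ is zero. Then {\rm(S)} holds.
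\end{lemma}

\begin{proof}
Let $\rho$ solve \eqref{rho} with $\delta=0$ and $\xi=0$. Both $\rho$ and $\phi$ belong to $\mathcal Z$ and have derivatives in $\mathcal Z'$. The product rule is then justified by mollification in time, and it gives $\langle\rho(T),\phi(T)\rangle=\int_0^T\langle\zeta,\phi\rangle\,\dd t$. If $\phi(T)$ is orthogonal to all the states reachable with $\zeta\in L^2(0,T;\HH_0)$, it follows that $\HH_0\subset M_\phi$. These states are therefore dense in $H$, and $\mathfrak m(u_0,\xi)=0$ almost surely.
\end{proof}

The next lemma uses only the energy regularity of $u$ and $\phi$. We write $\dd_\tau f(t)=f(t+\tau)-f(t)$ for $t\le T-\tau$, and $\dd_\tau f(t)=0$ for $t>T-\tau$.

\begin{lemma}\label{L:bracket}
Almost surely, the following holds for every solution of \eqref{adj}. If $\HH_0\subset M_\phi$, then $M_\phi$ is $e$-invariant for all $e\in\HH_0\cap\Sm$.
\end{lemma}

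\begin{proof}
If $q\in\mathcal Z$ and $\partial_tq\in\mathcal Z'$, then
\[
\|\dd_\tau q\|^2_{L^2(0,T;H)}\le\|\dd_\tau q\|_{\mathcal Z'}\|\dd_\tau q\|_{\mathcal Z}=o(\tau),
\]
because the first factor is $O(\tau)$ and translations are continuous in $\mathcal Z$. This applies to $\phi$ and to $u-z$. We work on the event of Lemma~\ref{L:incr} and let $\tau$ run through the sequence given there. Then both $\dd_\tau\phi$ and $\dd_\tau(u-W)$ are $o(\sqrt\tau)$ in $L^2(0,T;H)$.

Let $f\in M_\phi\cap\Sm$, and put $\mathfrak b(v,w)=\langle\tB(v,f),w\rangle$. Integration by parts gives
\[
|\mathfrak b(v,w)|\le C\min\{\|v\|_V\|w\|,\ \|v\|\|w\|_V\}.
\]
In particular, $\mathfrak b(v,w)=\langle v,Gw\rangle$ for a bounded operator $G:V\to H$. Since $\langle f,\phi\rangle\equiv0$, equation \eqref{adj} gives $\langle Af,\phi\rangle+\mathfrak b(u,\phi)=0$ for almost every $t$. Taking increments, we get
\[
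\langle\dd_\tau u(t),G\phi(t)\rangle=-\langle Af,\dd_\tau\phi(t)\rangle-\mathfrak b\big(u(t+\tau),\dd_\tau\phi(t)\big).
\]
As $u,\phi\in L^2(0,T;V)$, it follows that $\int_0^T|\langle\dd_\tau W,G\phi\rangle|\,\dd t=o(\sqrt\tau)$. By Lemma~\ref{L:incr}(b), $G\phi(t)\perp\HH_0$ for almost every $t$. Thus $\langle\tB(e,f),\phi(t)\rangle=0$ for almost every $t$, and for all $t$ by continuity.
\end{proof}

\subsection{The nonlinear equation}

Write $u_0\rightsquigarrow u_1$ if, for every $\eps>0$, there are $t\in(0,\eps)$ and $\zeta\in L^2(0,t;\HH_0)$ with $\|S_t(u_0,\zeta)-u_1\|<\eps$. This relation is closed in $u_1$. It is transitive because $S_t$ is continuous in the initial condition. Hence
\[
\TT=\{f\in H:\ u_0\rightsquigarrow u_0+sf\text{ for all }u_0\in H,\ s\ge0\}
\]
is a closed convex cone, and $\TT_0=\TT\cap(-\TT)$ is a closed subspace.

\begin{lemma}\label{L:AS}
\begin{itemize}
\item[\rm(a)] $\HH_0\subset\TT_0$, and $-B(f)\in\TT$ for every $f\in\TT_0\cap\Sm$.
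\item[\rm(b)] If $e\in\HH_0\cap\Sm$ and $B(e)\in\HH_0$, then $\TT_0$ is $e$-invariant.
\item[\rm(c)] If $\TT=H$, then {\rm(I)} holds.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $f\in\Sm$ and $g\in H$, let
\[
v(t)=S_{\delta t}(u_0+\delta^{-1/2}f,\delta^{-1}g)-\delta^{-1/2}f,\qquad t\in[0,1].
\]
With $g_*=g-B(f)$, this function satisfies
\[
\partial_tv+\delta(Av+B(v)-h)+\delta^{1/2}(Af+\tB(f,v))=g_*,\qquad v(0)=u_0.
\]
Since $Af\in H$ and $\nabla f$ is bounded, we have for $\delta\le1$
\[
\|v(t)\|^2\le\|u_0\|^2+2\int_0^t\langle g_*,v\rangle\,\dd s+C\delta^{1/2}\int_0^t(1+\|v\|^2)\,\dd s.
\]
So $v$ is bounded in $H$. Testing the equation against elements of $\VV$, we see that $v(t)\wto u_0+tg_*$ as $\delta\to0$. The last inequality then gives $\limsup\|v(1)\|\le\|u_0+g_*\|$. Therefore $v(1)\to u_0+g-B(f)$ strongly.

Taking $f=0$, we get $\HH_0\subset\TT_0$. Now take $g=0$ and $f\in\TT_0\cap\Sm$. The translations by $\pm\delta^{-1/2}f$ can be approximated in arbitrarily short time, so $u_0\rightsquigarrow u_0-B(f)$. Replacing $f$ by $\sqrt sf$ completes the proof of (a).

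(b) For $f\in\TT_0\cap\Sm$, the cone $\TT$ contains
\[
\eps^{-2}B(e)-B(\eps^{-1}e\pm\eps f)=\mp\tB(e,f)-\eps^2B(f).
\]
It remains to let $\eps\to0$.

(c) Take $\hat u=0$, and fix $t,\eps>0$. There are $\eps',t'>0$ such that uncontrolled solutions issued from $B_H(0,\eps')$ stay in $B_H(0,\eps)$ on $[0,t']$. Steer the solution into $B_H(0,\eps')$ in less than the remaining time, and then switch off the control for a time $t'$ or until time $t$. Repeating this finitely many times, we reach time $t$ inside $B_H(0,\eps)$.
\end{proof}

\section{Construction of degenerate noises}\label{S:deg}

\subsection{Saturation in a disc}

Let $\DD$ be the open unit disc. We identify $x$ with $x_1+ix_2$ and write $\partial,\bar\partial=\frac12(\partial_1\mp i\partial_2)$. Fix $\varpi\in C^\infty([0,\infty))$ that is positive on $[0,1)$ and zero on $[1,\infty)$. Let $p_j$ be the real orthogonal polynomial of degree $j\ge0$ for the weight $s\varpi(s)$.

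For $m\ge1$, let $\Gamma_m$ be the $(m-1)$-fold primitive from $0$ of $s\varpi(s)p_{m-1}(s)$. By orthogonality, $\Gamma_m(s)=0$ for $s\ge1$, and $s^{-m}\Gamma_m(s)$ is smooth at $0$. Hence
\[
\chi_m(x)=\bar x^{-m}\Gamma_m(|x|^2)
\]
is smooth on $\R^2$ and supported in $\overline\DD$. Direct differentiation gives
\begin{equation}\label{chi}
x^\perp\cdot\nabla\chi_m=im\chi_m,\qquad\partial^{m-1}\chi_m=x\,(\varpi p_{m-1})(|x|^2).
\end{equation}

\begin{lemma}\label{L:cyclic}
Let $\mathcal N$ be a complex vector space of smooth functions supported in $\overline\DD$. Suppose that it is closed in $C^\infty$, stable under $\partial_1$, $\partial_2$, and conjugation, and contains all the $\chi_m$. Then $\partial_1\psi,\partial_2\psi\in\mathcal N$ for every $\psi\in C_0^\infty(\DD)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of smooth functions on $[0,\infty)$ supported in $[0,1)$. For $G\in\mathcal F$, approximate $G/\varpi$ by polynomials in $C^\infty([0,1])$. By \eqref{chi}, we get $xG(|x|^2)\in\mathcal N$.

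Applying $\bar\partial^j$ gives $x^{j+1}G^{(j)}(|x|^2)\in\mathcal N$, and every element of $\mathcal F$ is the $j$-th derivative of another one. Thus $x^jG(|x|^2)$ and $\bar x^jG(|x|^2)$ belong to $\mathcal N$ for all $j\ge1$ and $G\in\mathcal F$. For $j=0$, we still have $\bar\partial[G(|x|^2)]=xG'(|x|^2)\in\mathcal N$.

It follows that $\bar\partial\psi\in\mathcal N$ whenever $\psi$ is a polynomial in $x,\bar x$ multiplied by some $G(|x|^2)$. By the Weierstrass theorem, the same is true for all $\psi\in C_0^\infty(\DD)$. Conjugation gives $\partial\psi\in\mathcal N$.
\end{proof}

Fix a smooth non-increasing function $\vartheta$ equal to $1$ on $[0,1.2]$ and to $0$ on $[1.3,\infty)$. Consider the two vortices
\[
\mathfrak r_1(x)=\vartheta(|x|)x^\perp,\qquad\mathfrak r_2(x)=\mathfrak r_1(x_1-0.1,x_2).
\]
They are supported in $1.4\,\overline\DD$ and are rigid rotations near $\overline\DD$. Each $(\mathfrak r_i\cdot\nabla)\mathfrak r_i$ is a gradient. If $f=\nabla^\perp\psi$ and $\psi$ is smooth and supported in $\overline\DD$, then
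\begin{equation}\label{rot}
(\mathfrak r_i\cdot\nabla)f+(f\cdot\nabla)\mathfrak r_i=\nabla^\perp(\mathfrak r_i\cdot\nabla\psi)-2\nabla\psi.
\end{equation}

Call a finite or countable family of discs $\DD_k=y_k+\ell_k\DD$, $k\ge1$, \emph{separated} if the closed discs $y_k+1.4\,\ell_k\overline\DD$ are pairwise disjoint and contained in $D$. Write $f^{[k]}(x)=f((x-y_k)/\ell_k)$. To such a family we attach three fields:
\begin{equation}\label{E}
E_i=\sum_kc_k\ell_k\mathfrak r_i^{[k]}\quad(i=1,2),\qquad E_3=\sum_k\sum_{m\ge1}\eps_{km}\nabla^\perp\re\chi_m^{[k]}.
\end{equation}
The numbers $c_k\in(0,1]$ are chosen linearly independent over $\mathbb Q$ and so small that the first two series converge in every Sobolev space. The numbers $\eps_{km}>0$ satisfy $\eps_{km}\|\chi_m^{[k]}\|_{H^{k+m+4}}\le2^{-k}e^{-m^2}$. The three fields are smooth and belong to $\Sm$, and $B(E_1)=B(E_2)=0$.

\begin{lemma}\label{L:disc}
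Let $E_0\in\Sm$ satisfy $\tB(E_1,E_0)=0$. Let $M$ be a closed subspace that contains $E_0+E_3$ and is $E_1$- and $E_2$-invariant. Then $E_0\in M$, and for each $\phi\in M^\perp$ the distribution $\curl\phi$ is constant on every $\DD_k$.
\end{lemma}

\begin{proof}
By \eqref{chi} and \eqref{rot}, applying $\tB(E_1,\cdot)$ to $E_0+E_3$ a total of $n\ge1$ times gives
\[
\sum_{k,m}\eps_{km}\nabla^\perp\re\big((imc_k)^n\chi_m^{[k]}\big)\in\Sm.
\]
By induction, all these fields lie in $M$. For $\phi\in M^\perp$, the real-analytic function
\[
t\mapsto\langle E_0,\phi\rangle+\sum_{k,m}\eps_{km}\re\Big(e^{imc_kt}\int\nabla^\perp\chi_m^{[k]}\cdot\phi\,\dd x\Big)
\]
thus vanishes at $t=0$ with all its derivatives, so it is identically zero. The series converges absolutely, and the frequencies $0$ and $\pm mc_k$ are distinct. Hence all the coefficients vanish. We conclude that $M$ contains $E_0$ and the real and imaginary parts of each $\nabla^\perp\chi_m^{[k]}$.

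Fix $k$. Let $\mathcal N$ consist of the smooth functions $\psi$ supported in $\overline\DD$ for which the real and imaginary parts of $\nabla^\perp\psi^{[k]}$ belong to $M$. By \eqref{rot}, this space is stable under $x^\perp\cdot\nabla$ and $x^\perp\cdot\nabla-0.1\,\partial_2$. It is therefore stable under $\partial_2$ and under the commutator $[x^\perp\cdot\nabla,\partial_2]=\partial_1$. Lemma~\ref{L:cyclic} now shows that $\nabla\curl\phi=0$ in $\DD_k$.
\end{proof}

One more bracket eliminates potential flows. In the next lemma, a vector field $e$ is regarded as a complex-valued function.

\begin{lemma}\label{L:pot}
Let $U\subset D$ be an open disc, and let $e\in\Sm$ be smooth. Suppose that there is an open annulus in $U$, concentric with it, on which $\bar\partial e$ has no zeros and has winding number $2$. If $M$ is $e$-invariant and contains $\nabla^\perp C_0^\infty(U)$, then every $\phi\in M^\perp$ is constant on $U$.
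\end{lemma}

\begin{proof}
In $U$ we have $\curl\phi=\diver\phi=0$. So $\Theta=\phi_1-i\phi_2$ is holomorphic there, and $\nabla\phi$ is symmetric. For $f\in\nabla^\perp C_0^\infty(U)$, integration by parts gives
\[
0=\langle\tB(e,f),\phi\rangle=-2\int v\cdot f\,\dd x,\qquad v=(e\cdot\nabla)\phi.
\]
Thus $\curl v=0$ in $U$. Since $v_1-iv_2=e\Theta'$ and $2\bar\partial(v_1-iv_2)=\diver v-i\curl v$, the function $\Theta'\bar\partial e$ is real.

Suppose that $\Theta'\not\equiv0$, and choose a circle in the annulus that avoids its zeros. On this circle, $\Theta'\bar\partial e$ is real and non-zero, so its winding number is $0$. By the argument principle, the same number is at least $2$. This is a contradiction.
\end{proof}

The hypothesis on $e$ holds for $\mathfrak r_1$ and its rescalings, because $\bar\partial\mathfrak r_1=ix^2\vartheta'(|x|)/(2|x|)$. We also note that a constant field in $H$ is orthogonal to $\VV$ and is therefore zero.

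\subsection{Proof of part (B)}

{\it Step 1: a covering of $D$.} Let $\varrho(x)=\min\{1,\operatorname{dist}(x,\R^2\setminus D)\}$. For $n\ge0$, put $\ell=2^{-n}/100$ and tile the plane by regular hexagons of circumradius $0.95\,\ell$. Color them with three colors so that centers of the same color are at distance at least $2.85\,\ell$. Keep the discs of radius $\ell$ around the centers of those hexagons that meet the set $\{2^{-n-1}<\varrho\le2^{-n}\}$.

The discs obtained for all $n$ cover $D$. On the concentric closed discs of radius $1.4\,\ell$, we have $0.47<2^n\varrho<1.03$. Sorting the discs by color and by the parity of $n$ thus gives at most six separated families. If $D=\R^2$, only $n=0$ occurs, and there are three families. Let $\mathcal E$ consist of the fields \eqref{E} attached to the non-empty families.

\smallskip\noindent{\it Step 2: saturation.} Let $M\supset\mathcal E$ be a closed subspace that is invariant for all the fields of the form $E_1$ and $E_2$. We claim that $M=H$.

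Let $\phi\in M^\perp$. By Lemma~\ref{L:disc} with $E_0=0$, the distribution $\curl\phi$ is locally constant, so it is constant on $D$. We have $\mathfrak r_1=\nabla^\perp\psi_1$ for a compactly supported function $\psi_1\le0$, and the $c_k$ are positive. Hence $\langle\phi,E_1\rangle=0$ forces $\curl\phi=0$.

As $\phi\in M^\perp$ was arbitrary, $M$ contains $\nabla^\perp C_0^\infty(D)$. Apply Lemma~\ref{L:pot} with $e=E_1$ and $U=y_k+1.4\,\ell_k\DD$. It shows that $\phi$ is constant on $U$. Since $\phi$ is harmonic in $D$, it is constant in $D$, and so $\phi=0$.

\smallskip\noindent{\it Step 3: conclusion.} Assume that $\mathcal E\subset\HH_0$. By Lemma~\ref{L:bracket}, Step 2 applies to $M_\phi$ whenever $\HH_0\subset M_\phi$. Lemma~\ref{L:dual} then gives (S). By Lemma~\ref{L:AS}(a),(b), Step 2 also applies to $\TT_0$, and Lemma~\ref{L:AS}(c) gives (I). It remains to apply Theorem~\ref{T:crit}.\qed

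\subsection{Proof of part (C)}

Take a family consisting of one disc $\DD_1$ with $y_1+1.4\,\ell_1\overline\DD\subset\omega$. Let $E_0(x)=\mathfrak r_1(2(x-y_1)/\ell_1)$. Its stream function is radial, non-positive, and supported in $\DD_1$, so $\tB(E_1,E_0)=0$ by \eqref{rot}. Choose the $\eps_{1m}$ so small that $e=E_0+E_3$ satisfies the hypothesis of Lemma~\ref{L:pot} with $U=\DD_1$. Let $\HH_\omega$ be the span of $E_1$, $E_2$, and $e$.

Condition (I) holds by Lemma~\ref{L:small}. To check (S), let $\phi$ solve \eqref{adj} with $\HH_0\subset M_\phi$. By Lemma~\ref{L:bracket}, the space $M_\phi$ is invariant for $E_1$, $E_2$, and $e$. By Lemma~\ref{L:disc}, every element of $M_\phi^\perp$ has constant curl in $\DD_1$ and is orthogonal to $E_0$, so this curl is zero. Thus $M_\phi\supset\nabla^\perp C_0^\infty(\DD_1)$.

Lemma~\ref{L:pot} now shows that, for every $t$, the field $\phi(t)$ is constant on $\DD_1$. By the unique continuation result of Proposition~\ref{P:UC}, $\phi=0$. We conclude by Lemma~\ref{L:dual} and Theorem~\ref{T:crit}.\qed

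\subsection{Proof of part (D)}

Let $D=\R^2$, so that $H^\infty\subset\Sm$. For $e\in H^\infty$, define $\Lambda_0(e)=e$ and $\Lambda_n(e)=\tB(e,\Lambda_{n-1}(e))$.

\begin{proposition}\label{P:gen}
There is a residual set $\mathcal G\subset H^\infty$ with the following property. If $e\in\mathcal G$, $\phi\in H$, and $\langle B(\Lambda_n(e)),\phi\rangle\ge0$ for all $n$, then $\phi=0$.
\end{proposition}

\begin{proof}
{\it Step 1: an oscillating perturbation.} Fix a real function $\mathsf a\in C_0^\infty(\R^2)$ and a vector $k\in\mathbb Z^2\setminus\{0\}$. Put
\[
O=\{e\in H^\infty:e\cdot k\ne0\text{ on }\supp\mathsf a\},\qquad G=\tfrac12\Pi\diver(\mathsf a^2k^\perp\otimes k^\perp).
\]
We show that there is $C_*=C_*(\mathsf a,k)>\|G\|$ such that, for every weakly open set $\mathcal U\ni G$, the open set
\[
O_{\mathcal U}=\{e\in O:\ B(s\Lambda_n(e))\in\mathcal U\cap B_H(0,C_*)\text{ for some }s>0,\ n\ge0\}
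\]
is dense in $O$.

Let $\mathcal O$ be the class of families $\sum_{|j|\le J}\mathsf A_{j,\lambda}e^{ij\lambda k\cdot x}$, indexed by $\lambda\ge1$, whose amplitudes are bounded in every $H^s(\R^2;\mathbb C^2)$. We have $\Pi(\mathsf Ae^{i\lambda k\cdot x})=(\Pi_\lambda\mathsf A)e^{i\lambda k\cdot x}$, where the Fourier multiplier $\Pi_\lambda$ has norm at most $1$ on every $H^s$. As $\lambda\to\infty$, it converges strongly to the pointwise projection onto $k^\perp$.

Two facts follow. First, $\tB(\mathcal O,\mathcal O)\subset\lambda\mathcal O$. Second, let $e_0\in H^\infty$, and suppose that $\mathsf A_\lambda\to\mathsf A$ in every $H^s$, with $\mathsf A$ parallel to $k^\perp$. Then the amplitude of $\lambda^{-1}\tB(e_0,\mathsf A_\lambda e^{i\lambda k\cdot x})$ converges to $i(e_0\cdot k)\mathsf A$ in every $H^s$.

Given $e_0\in O$ and an integer $l\ge2$, put $n=2l$ and
\[
w_\lambda=\re\Pi\Big(\tfrac12(ie_0\cdot k)^{-n}\mathsf ak^\perp e^{i\lambda k\cdot x}\Big),\qquad e_\lambda=e_0+\lambda^{-l}w_\lambda.
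\]
Then $e_\lambda\to e_0$ in $H^{l-1}$. So $e_\lambda$ lies in any prescribed neighborhood of $e_0$ if first $l$ and then $\lambda$ is large enough.

The derivative of the polynomial $\Lambda_n$ satisfies $\Lambda_1'(e_0)w=2\tB(e_0,w)$ and
\[
\Lambda_j'(e_0)w=\tB(e_0,\Lambda_{j-1}'(e_0)w)+\tB(w,\Lambda_{j-1}(e_0)).
\]
For $j\ge2$, the last term is of lower order in $\lambda$. Hence
\[
f_\lambda:=\lambda^{-n}\Lambda_n'(e_0)w_\lambda=\re(\mathsf A_\lambda e^{i\lambda k\cdot x}),\qquad\mathsf A_\lambda\to\mathsf ak^\perp\text{ in every }H^s,
\]
and $\mathsf A_\lambda e^{i\lambda k\cdot x}$ is divergence-free. The terms of $\Lambda_n(e_\lambda)$ of degree at least two in $w_\lambda$ belong to $\lambda^{n-2l}\mathcal O=\mathcal O$, as does $\Lambda_n(e_0)$. Therefore
\[
\lambda^{-l}\Lambda_n(e_\lambda)\in f_\lambda+\lambda^{-l}\mathcal O,\qquad\|B(\lambda^{-l}\Lambda_n(e_\lambda))-B(f_\lambda)\|=O(\lambda^{1-l}).
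\]
The identity $i\lambda k\cdot\mathsf A_\lambda=-\diver\mathsf A_\lambda$ gives $\|B(f_\lambda)\|\le C\|\mathsf A_\lambda\|_{L^\infty}\|\nabla\mathsf A_\lambda\|$. The limit of the right-hand side depends only on $\mathsf a$ and $k$, and this defines $C_*$. Finally, $f_\lambda\otimes f_\lambda\wto\frac12\mathsf a^2k^\perp\otimes k^\perp$, so $B(f_\lambda)\wto G$. Thus $e_\lambda\in O_{\mathcal U}$ for large $\lambda$.

\smallskip\noindent{\it Step 2: the residual set.} Fix a non-zero bump function, and let $\mathsf a$ range over its rational translates and dilates. For each pair $(\mathsf a,k)$, let $\mathcal U$ range over a countable base of weak neighborhoods of $G$ relative to $B_H(0,C_*)$. Remove from $H^\infty$ the nowhere dense sets $O\setminus O_{\mathcal U}$.

Remove also, for each $j\ge1$, the closed set of fields having a degenerate zero in $\{|x|\le j\}$. It is nowhere dense by Sard's theorem, since one can add a small element of $\VV$ that is constant near this ball. What remains is the set $\mathcal G$.

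Let $e\in\mathcal G$, and let $\phi$ be as in the statement. Whenever $e\in O$, the field $G$ is a weak limit of positive multiples of the $B(\Lambda_n(e))$, so $\langle G,\phi\rangle\ge0$. In terms of the trace-free distribution $\Sigma=\nabla\phi+\nabla\phi^{\mathsf T}$, this reads $\langle\Sigma k^\perp\cdot k^\perp,\mathsf a^2\rangle\le0$.

Suppose that $e(x_0)\ne0$. For all but at most two directions $k$, both $e\cdot k$ and $e\cdot k^\perp$ are non-zero near $x_0$. For these $k$, the inequality holds for both $k$ and $k^\perp$, and it is an equality because $\Sigma$ is trace-free. Since the functions $\mathsf a^2$ are mollifiers, $\Sigma=0$ near $x_0$.

The zero set of $e$ is discrete, so its complement is connected and has full measure. There $\phi$ is an infinitesimal rigid motion. As $\phi\in L^2(\R^2)$, it is zero.
\end{proof}

Let $e\in\mathcal G$. In case (i), condition (I) follows from Lemma~\ref{L:small}. In case (ii), Lemma~\ref{L:AS} gives $\Lambda_n(e)\in\TT_0$ and then $-B(\Lambda_n(e))\in\TT$. By Proposition~\ref{P:gen} and the Hahn--Banach theorem, $\TT=H$, so (I) holds again.

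To prove (S) in both cases, let $\phi$ solve \eqref{adj} with $\HH_0\subset M_\phi$, on the event of Lemma~\ref{L:incr}. The data $h$ and $g_j$ belong to $H^\infty$. By the standard parabolic smoothing in $\R^2$, the function $\tilde y=u-W$ belongs to $C^1((0,T];H^\infty)$, and
\[
\partial_t\tilde y=F_0(u),\qquad F_0(u)=h-Au-B(u).
\]
Consider the continuous polynomial vector fields on $H^\infty$, with the bracket $[F_1,F_2]=F_2'F_1-F_1'F_2$. Let $\mathcal I$ be the space of those $F$ for which $\langle\phi(t),F(u(t))\rangle=0$ on $(0,T]$. It contains the constant fields $g_j$.

For $F\in\mathcal I$, the function $\mathsf p(t,x)=\langle\phi(t),F(\tilde y(t)+x)\rangle$ is a polynomial in $x\in\HH_0$ whose coefficients are $C^1$ in $t$, and $\mathsf p(t,W(t))=0$. Taking increments gives, for $t$ bounded away from $0$,
\[
\langle\nabla_x\mathsf p(t,W(t)),\dd_\tau W(t)\rangle=O(\tau+\|\dd_\tau W(t)\|^2).
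\]
By Lemma~\ref{L:incr}, $\nabla_x\mathsf p(t,W(t))=0$. In other words, $[g_j,F]\in\mathcal I$. Iterating, we see that all the derivatives of $\mathsf p(t,\cdot)$ vanish at $W(t)$, so $\mathsf p\equiv0$. By \eqref{adj},
\[
0=(\partial_t\mathsf p)(t,W(t))=\langle\phi(t),[F_0,F](u(t))\rangle,
\]
that is, $[F_0,F]\in\mathcal I$.

By the Jacobi identity, $[\mathfrak L,\mathcal I]\subset\mathcal I$ for the Lie algebra $\mathfrak L$ generated by $F_0$ and the $g_j$. If $f_1,f_2$ are constant fields in $\mathfrak L\cap\mathcal I$, then so is $\tB(f_1,f_2)=-[f_1,[f_2,F_0]]$. Hence all the fields $B(\Lambda_n(e))$ belong to $\mathcal I$, and Proposition~\ref{P:gen} gives $\phi=0$. Lemma~\ref{L:dual} and Theorem~\ref{T:crit} complete the proof of the Main Theorem.\qed

\appendix

\section{Increments of the noise}

The following lemma is a Hilbert space version of a result of Wschebor~\cite{W92}.

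\begin{lemma}\label{L:incr}
There are a sequence $\tau\to0$ and an event of probability one on which the following statements hold along this sequence.
\begin{itemize}
\item[\rm(a)] In $L^2(0,T;H)$, we have $\dd_\tau W=O(\sqrt\tau)$ and $\dd_\tau(z-W)=o(\sqrt\tau)$.
\item[\rm(b)] For all $c\in L^2(0,T;H)$ simultaneously,
\[
\frac1{\sqrt\tau}\int_0^T|\langle\dd_\tau W,c\rangle|\,\dd t\to\sqrt{\frac2\pi}\int_0^T\|Q^*c\|_{\ell^2}\,\dd t.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have
\[
\dd_\tau(z-W)(t)=(e^{-\tau A}-I)z(t)+\int_t^{t+\tau}(e^{-(t+\tau-s)A}-I)\,\dd W(s).
\]
For $f\in V$, the spectral theorem shows that $\tau^{-1}\|(e^{-\tau A}-I)f\|^2$ is at most $\|f\|_V^2$ and tends to zero. The second moment of the stochastic integral equals $\sum_j\int_0^\tau\|(e^{-sA}-I)g_j\|^2\dd s=o(\tau)$. Hence $\E\|\dd_\tau(z-W)\|^2_{L^2(0,T;H)}=o(\tau)$.

The variables $\tau^{-1/2}\dd_\tau W(t)$, $t\le T-\tau$, have the law of $W(1)$ and are independent at times more than $\tau$ apart. Therefore, with variances of order $\tau$, the quantity $\tau^{-1}\int_0^T\|\dd_\tau W\|^2\dd t$ converges to $T\mathcal B_0$, and (b) holds for each fixed step function $c$.

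A diagonal argument gives almost sure convergence along one sequence, for a countable dense set of step functions. By the first bound in (a), the functionals in (b) are uniformly Lipschitz in $c\in L^2(0,T;H)$. So (b) extends to all $c$.
\end{proof}

\section{Unique continuation for the adjoint equation}

The next result is of the type obtained in~\cite{SS87,FL96}. We give a proof because no time regularity of $u$ is available.

\begin{proposition}\label{P:UC}
Suppose that $\HH_0$ is a finite-dimensional subspace of $\VV$ and that $h\in\VV$. Let $\phi\in\YY_T$ solve \eqref{adj}. If $\phi(t,x)=c(t)$ for all $t$ and all $x$ in some open disc, then $\phi=0$.
\end{proposition}

\begin{proof}
{\it Step 1: $u$ and $\nabla u$ are locally bounded in $D_T$.} This is the classical interior regularity argument; compare~\cite{St88}. The function $w=\curl(u-W)\in L^2(D_T)$ satisfies
\[
\partial_tw-\nu\Delta w+\diver(uw)=f-aw,
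\]
where $f=\curl h+(\nu\Delta-a-u\cdot\nabla)\curl W\in L^4(D_T)$. Let $\mathcal JF$ be the heat potential of $\diver F$ on $(0,T)\times\R^2$. By the parabolic Hardy--Littlewood--Sobolev inequality, $\mathcal J$ maps $L^p$ to $L^q$ when $1<p<4$ and $1/q=1/p-1/4$. For $\theta\in C_0^\infty(D_T)$, we have $\theta w+\mathcal J(u\theta w)=w_0$, where $w_0$ is the heat potential of
\[
\theta f+(\partial_t\theta+\nu\Delta\theta+u\cdot\nabla\theta-a\theta)w-2\nu\diver(w\nabla\theta).
\]
Fix $q\in(2,\infty)$. If $\supp\theta$ is small, then so is the $L^4$-norm of $u$ on it. The map $v\mapsto\mathcal J(\mathbb I_{\supp\theta}uv)$ is then a contraction in both $L^2$ and $L^q$. Hence $w_0\in L^q$ implies $\theta w\in L^q$.

Since $w\in L^2$, we have $w_0\in L^4$, so $w\in L^4_{\rm loc}$. This in turn gives $w_0\in L^q$ and $w\in L^q_{\rm loc}$ for all $q<\infty$. Interior elliptic estimates and the bound $u\in C([0,T];H)$ show that $uw\in L^q_{\rm loc}$ for all $q<\infty$. Therefore $w$ is locally H\"older continuous, and the claim follows from the Schauder estimates.

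\smallskip\noindent{\it Step 2: a parabolic--elliptic system.} Let $\varsigma=\curl\phi$ and $\tilde\phi=\phi-c(t)$. Testing \eqref{adj} against $\nabla^\perp C_0^\infty(D)$, we get
\[
\partial_t\varsigma+\nu\Delta\varsigma-a\varsigma=-\curl\big((\nabla\phi+\nabla\phi^{\mathsf T})u\big),\qquad\Delta\tilde\phi=\nabla^\perp\varsigma.
\]
By Step 1 and interior estimates, first $\nabla\varsigma$ and $\nabla^2\phi$, and then $\partial_t\varsigma$ and $\nabla^2\varsigma$, belong to $L^2_{\rm loc}(D_T)$. The curl on the right-hand side equals $u\cdot\nabla\varsigma+O(|\nabla u||\nabla\phi|)$. So, on compact subsets of $D_T$,
\begin{equation}\label{sys}
|\partial_t\varsigma+\nu\Delta\varsigma|+|\Delta\tilde\phi|\le C\big(|\varsigma|+|\nabla\varsigma|+|\nabla\tilde\phi|\big).
\end{equation}

\noindent{\it Step 3: a Carleman estimate.} Let $\varphi=|x|^{-1}-b(t-t_0)^2$ and $\sigma\in\R$. For $v$ supported in a fixed compact subset of $\{x\ne0\}$ and for large $\lambda$, we claim that
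\begin{equation}\label{Carl}
\lambda\iint e^{2\lambda\varphi}(|v|^2+|\nabla v|^2)\le C\iint e^{2\lambda\varphi}|\sigma\partial_tv+\Delta v|^2.
\end{equation}
By density, we may take $v$ smooth. Put $Y=e^{\lambda\varphi}v$. Then $e^{\lambda\varphi}(\sigma\partial_t+\Delta)v=L_1Y+L_2Y-\lambda\sigma(\partial_t\varphi)Y$, where
\[
L_1=\Delta+\lambda^2|\nabla\varphi|^2,\qquad L_2=\sigma\partial_t-2\lambda\nabla\varphi\cdot\nabla-\lambda\Delta\varphi.
\]
Norms and inner products are now taken in space-time. Since $\nabla\varphi$ does not depend on $t$, integration by parts gives
\[
2\langle L_1Y,L_2Y\rangle=\iint\Big(4\lambda\varphi''(\nabla Y,\nabla Y)+4\lambda^3\varphi''(\nabla\varphi,\nabla\varphi)Y^2-\lambda(\Delta^2\varphi)Y^2\Big).
\]
The spatial Hessian $\varphi''$ has radial eigenvalue $2|x|^{-3}$ and tangential eigenvalue $-|x|^{-3}$. Let $I_1=\iint|x|^{-3}|\nabla Y|^2$ and $I_2=\lambda^2\iint|x|^{-3}|\nabla\varphi|^2Y^2$. Then
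\[
2\langle L_1Y,L_2Y\rangle\ge2\lambda(I_1+I_2)-6\lambda(I_1-I_2)-C\lambda\|Y\|^2.
\]
Multiplying $L_1Y$ by $|x|^{-3}Y$ shows that $I_1-I_2\le C\|L_1Y\|\|Y\|+C\|Y\|^2$. For large $\lambda$, we deduce
\[
\lambda\|\nabla Y\|^2+\lambda^3\|Y\|^2\le C\|L_1Y+L_2Y\|^2.
\]
The term containing $\partial_t\varphi$ contributes at most $C\lambda^2\|Y\|^2$ and is absorbed. This proves \eqref{Carl}.

\smallskip\noindent{\it Step 4: propagation.} Suppose that $\tilde\phi=0$ on $(0,T)\times\{|x|<\ell\}$, and that $\{|x|\le\ell'\}\subset D$ for some $\ell'>\ell$. Fix $t_0\in(0,T)$. Choose $\theta\in C_0^\infty(D_T)$ equal to $1$ for $|t-t_0|\le\eps$ and $|x|\le\ell'$, and take $b=1/(\ell\eps^2)$. Then $\varphi\le1/\ell'$ at all points with $|x|\ge\ell$ where a derivative of $\theta$ is non-zero.

Apply \eqref{Carl} to $\theta\varsigma$ with $\sigma=1/\nu$, and to $\theta\tilde\phi$ with $\sigma=0$. Adding the two estimates and using \eqref{sys}, we obtain, for large $\lambda$,
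\[
\iint e^{2\lambda\varphi}|\theta\tilde\phi|^2\le Ce^{2\lambda/\ell'}.
\]
Letting $\lambda\to\infty$, we see that $\theta\tilde\phi=0$ wherever $\varphi>1/\ell'$. Since $t_0$ is arbitrary, $\tilde\phi=0$ on $(0,T)\times\{|x|<\ell'\}$. The origin can be placed anywhere, and $D$ is connected, so $\tilde\phi=0$ in $D_T$. Thus $\phi(t)$ is a constant field in $H$, and it vanishes.
\end{proof}

\section{A lower bound for the mixing rate}

In this appendix, \eqref{coer} is not assumed, and $V$ carries the norm of $H^1$. The solutions of \eqref{NS} and their bounds on finite time intervals are unaffected.

\begin{proposition}\label{P:lower}
Suppose that the Poincar\'e inequality fails in $V$. Then, for every probability measure $\mu$ on $H$ and every $t\ge0$,
\[
\sup_{\|u_0\|\le1}\|P_t(u_0,\cdot)-\mu\|_{\mathcal L}^*\ge\tfrac12e^{-at}.
\]
\end{proposition}

\begin{proof}
Take $\varphi_n\in\VV$ with $\|\varphi_n\|=1$ and $\|\nabla\varphi_n\|\to0$. Then $\varphi_n\wto0$ in $V$. The solutions $u^n$ issued from $\varphi_n$ are almost surely bounded in $\YY_t$. When the equation is tested against $\varphi_n$, the viscous term, the nonlinear term, and both forces tend to zero uniformly on $[0,t]$. Hence $\langle u^n(t),\varphi_n\rangle\to e^{-at}$ almost surely.

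The functions $f_n(u)=\min\{1,|\langle u,\varphi_n\rangle|\}$ satisfy $\|f_n\|_{\lip}\le2$. We have $\E f_n(u^n(t))\to e^{-at}$, whereas $\int f_n\,\dd\mu\to0$ by dominated convergence.
\end{proof}

\end{document}
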